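\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3.2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}

\newtheorem{Thm}{\textbf{Theorem}}[section]
\newtheorem{Lemma}[Thm]{\textbf{Lemma}}
\newtheorem{Cor}[Thm]{\textbf{Corollary}}
\newtheorem{Prop}[Thm]{\textbf{Proposition}}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{\textbf{Definition}}
\newtheorem{Rmk}[Thm]{\textbf{Remark}}
\newtheorem{Notation}[Thm]{\textbf{Notation}}
\newtheorem{Question}{\textbf{Question}}
\numberwithin{equation}{section}

\title[Twisted counts of tori and deformation cones]{Twisted counts of tori and the deformation cones of simply connected symplectic $4$-manifolds}
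\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
A cohomology class reached by deforming a symplectic form on a closed $4$-manifold has positive square and is positive on the classes detected by the Gromov-Taubes invariant. We show that these conditions are not sufficient, even for a homotopy $K3$ surface with the Seiberg-Witten invariants of a K\"ahler surface. More generally, we prove that the deformation cone of the simply connected $4$-manifold associated with a hyperbolic fibered link projects exactly onto Thurston's fibered cone, while the Seiberg-Witten invariants see only the Alexander polynomial. The new obstructions come from holomorphic tori that cancel in Taubes' count. We detect them by twisting the count with a bundle defined over the complement of other holomorphic tori.
\end{abstract}

\maketitle
\tableofcontents

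\section{Introduction}

The \emph{deformation cone} $\D(X,\omega)\subset H^2(X,\R)$ of a closed symplectic $4$-manifold is the set of classes of the forms that can be joined to $\omega$ by a path of symplectic forms. The Gromov-Taubes invariant $\GT$ of \cite{Ta1} counts holomorphic curves and is constant along such a path. So $\D(X,\omega)$ is contained in the \emph{Taubes cone}
$$\T(X,\omega):=\{a\ |\ a^2>0,\ a(A)>0 \mbox{ whenever } A\neq0 \mbox{ and } \GT(X,A)\neq 0\}.$$
If $b_2^+(X)>1$, the Taubes cone is determined by the canonical class and the Seiberg-Witten invariants (\cite{Ta2}).

Deciding which classes contain symplectic forms is a basic problem in dimension four; see Li's survey \cite{Li}. When $b_2^+=1$, inflation shows that the conditions above are the only ones (\cite{McD}, \cite{LL}). Li conjectured that they are also sufficient on minimal K\"ahler surfaces with $p_g>0$, and this has been verified for many elliptic surfaces (\cite{DL}). In the other direction, Friedl and Vidussi \cite{FV} proved that the symplectic classes on a product $S^1\times Y$ are governed by the fibered cones of $Y$. These can be smaller than the Seiberg-Witten invariants predict, by an example of Dunfield \cite{Du}. Their obstructions come from finite covers, and to our knowledge no obstruction beyond Taubes' has been found for a simply connected manifold.

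We consider the following two questions.

\begin{Question}\label{Q1}
If $X$ is simply connected, can every class in the component of $\T(X,\omega)$ containing $[\omega]$ be reached by deforming $\omega$?
\end{Question}

\begin{Question}\label{Q2}
Link surgery (\cite{FS}, \cite{MT}) turns a fibered link into a simply connected symplectic $4$-manifold, whose Seiberg-Witten invariant is the Alexander polynomial of the link. Is the deformation cone governed by the Alexander polynomial or by the Thurston norm?
\end{Question}

Our starting point is an idea of Spano \cite{Sp}. Along a deformation the curves counted by Taubes move by isotopies, so each of them can be weighted by an invariant of a bundle pulled back to it. On $S^1\times Y$ this recovers twisted Reidemeister torsions. Spano's bundles are defined over all of $X$, and on a simply connected manifold they have no monodromy. We use instead a bundle that exists only over the \emph{complement of a collection of other holomorphic tori}, and we count these collections as well.

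In Section \ref{S2} we recall the facts about holomorphic tori that we need. In Section \ref{S3} we define the twisted count and prove that it is invariant under deformation.

In Section \ref{S4} we compute it for link surgeries. Let $Y$ be the exterior of a hyperbolic link in $S^3$ with at least two components, and let $\Cone\subset H^1(Y,\R)$ be the open cone over a fibered face of its Thurston norm. Attaching to each boundary component of $S^1\times Y$ the complement of a fiber in the rational elliptic surface gives a simply connected manifold $X_Y$. A fibration in $\Cone$ determines a symplectic form $\omega_Y$ on $X_Y$, up to deformation (Subsection \ref{S4.2}). A curve $\gamma\subset Y$ gives a torus $T_\gamma:=S^1\times\gamma$, and we define
$$p:H^2(X_Y,\R)\longrightarrow H^1(Y,\R),\qquad p(a)(\gamma):=a(T_\gamma).$$
Let $\Orb$ be the set of closed orbits of the pseudo-Anosov flow of the fibration, including one orbit on each boundary torus.

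\begin{Thm}\label{ThmTori}
Let $\omega$ be joined to $\omega_Y$ by a path of symplectic forms and let $L\subset\Orb$ be finite. For a dense set of $\omega$-compatible almost complex structures $J$ there are pairwise disjoint embedded $J$-holomorphic tori $C_\gamma$, $\gamma\in L$, with $[C_\gamma]=[T_\gamma]$.
\end{Thm}

This holds also when the tori in the class $[T_\gamma]$ cancel in the ordinary count. It leads to the answer to Question \ref{Q2}.

\begin{Thm}\label{ThmCone}
$p\big(\D(X_Y,\omega_Y)\big)=\Cone$.
\end{Thm}

Following Dunfield, we then take a link from the kernel of the Burau representation, and obtain a negative answer to Question \ref{Q1}.

\begin{Thm}\label{ThmK3}
There is a symplectic $4$-manifold $(X,\omega)$ with the following properties.
\begin{enumerate}
\item $X$ is homeomorphic to the $K3$ surface. It has the Seiberg-Witten invariants of the K\"ahler surface obtained from an elliptic $K3$ surface by a logarithmic transformation of order $5$.
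\item The Taubes cone is the connected set $\{a\ |\ a^2>0,\ a(Z)>0\}$ for a primitive class $Z\in H_2(X)$.
\item There is a non-empty open subset of the Taubes cone that is disjoint from $\D(X,\omega)$.
\end{enumerate}
\end{Thm}

The same tori obstruct the existence of symplectic surfaces (Corollary \ref{CorSurf}).

We stress that our results concern the forms that can be joined to the given one. We do not know whether the classes in (3) contain symplectic forms of another deformation class, and we prove nothing about Li's conjecture for K\"ahler surfaces. If one of these classes does contain a symplectic form, then the space of symplectic forms on $X$ with a fixed canonical class is disconnected (Corollary \ref{CorAlt}). The $4$-manifolds for which we know such a disconnectedness, such as the irrational ruled surfaces of \cite{LWXZ}, have infinite fundamental group.

Besides those of Spano and Dunfield, we borrow two ideas from dimension three. Theorem \ref{ThmTori} is a four-dimensional analogue of the unremovability of pseudo-Anosov orbits, due to Asimov and Franks \cite{AF}. We rule out cancellations by means of the orientation character of the invariant foliations, as McMullen does in \cite{McM} to compare the Alexander and Teichm\"uller polynomials.

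\section{Review of Taubes' count of tori}\label{S2}

Homology groups have coefficients in $\Z$ unless stated otherwise. By a \emph{$J$-torus} we mean a connected embedded $J$-holomorphic curve of genus one.

\subsection{Tori in one-parameter families}
Let $(X,\omega)$ be a closed symplectic $4$-manifold. Let $\mathcal A\subset H_2(X)$ be a finite set of non-zero classes such that $A\cdot A'=0$ and $\langle c_1(TX),A\rangle=0$ for all $A,A'\in\mathcal A$. By positivity of intersections, distinct $J$-tori with classes in $\mathcal A$ are disjoint. We use the following results of Taubes \cite[Proposition 5.2 and Lemmas 5.8--5.11]{Ta1}; they are also summarized in \cite[Subsections 2.2 and 3.4]{Sp}.

\begin{Thm}[Taubes]\label{ThmTaubes}
There is a dense set of $\omega$-compatible almost complex structures, called \emph{generic}, for which the $J$-tori with classes in $\mathcal A$ are finite in number and regular. Each of them carries a sign $\epsilon(C)=\pm1$.

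Let $\omega_t$, $t\in[0,1]$, be a path of symplectic forms, and let $J_0$ and $J_1$ be generic for $\omega_0$ and $\omega_1$. Then they can be joined by a path of $\omega_t$-compatible structures $J_t$ along which the tori with classes in $\mathcal A$ move by smooth isotopies and keep their signs, except at finitely many values of $t$. At each exceptional value exactly one of the following events occurs.
\begin{itemize}
\item[(a)] Two tori $C^+$ and $C^-$, with the same class and opposite signs, exist on one side only and converge smoothly to the same embedded torus $C^*$.
\item[(b)] One torus $C'$ exists on one side only and converges to a double cover of an embedded torus $C^*$.
\end{itemize}
All the other tori, including $C^*$ in case \emph{(b)}, move smoothly through the exceptional value and keep their signs.
\end{Thm}

\subsection{Mapping tori}
Let $\psi$ be a diffeomorphism of a compact surface preserving an area form $\Omega$. Its mapping torus $M_\psi$ carries the suspension flow $\partial_t$ and a closed $2$-form induced by $\Omega$, which we denote by the same letter. On $S^1\times M_\psi$ we consider the symplectic form $ds\wedge dt+\Omega$. A compatible $J$ is \emph{standard} if it is independent of $s$, preserves the tangent planes of the pages and sends $\partial_s$ to $\partial_t$.

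The \emph{degree} of a closed orbit $\gamma$ is its period. Closed orbits are always understood to be simple. If $\gamma$ has degree $q$ and $1$ is not an eigenvalue of $d\psi^q$ along $\gamma$, then $\gamma$ is \emph{non-degenerate}, and its \emph{Lefschetz sign} is the sign of $\det(1-d\psi^q)$.

\begin{Prop}[{\cite[Section 2.6]{Hu}}]\label{PropSign}
If $J$ is standard and $\gamma$ is non-degenerate, then $T_\gamma$ is a regular $J$-torus and $\epsilon(T_\gamma)$ is the Lefschetz sign of $\gamma$.
\end{Prop}

In particular, for every $J'$ close to $J$ there is exactly one $J'$-torus close to $T_\gamma$ in the same class. It is isotopic to $T_\gamma$ and has the same sign.

\section{Twisted counts of tori}\label{S3}

\subsection{Definition of the twisted count}
Fix a list $\bA=(A_1,\dots,A_l)$ of non-zero classes in $H_2(X)$, possibly with repetitions, and a finite set $\B\subset H_2(X)$. We assume that:
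\begin{itemize}
\item all these classes have square zero, are pairwise orthogonal and are annihilated by $c_1(TX)$;
\item the classes in $\B$ are primitive, and no $A_i$ is an integer multiple of one of them.
\end{itemize}
Let $J$ be generic for these classes. A \emph{configuration} is a list $\bC=(C_1,\dots,C_l)$ of distinct $J$-tori with $[C_i]=A_i$. A \emph{probe} is a $J$-torus with class in $\B$. Every probe is disjoint from every configuration.

The universal Abelian cover of $X\setminus\bC$ is a flat bundle. Its pull-back to a probe $T$ has holonomy group
$$h_{\bC}(T):=\mathrm{Im}\big(H_1(T)\longrightarrow H_1(X\setminus\bC)\big).$$

\begin{Def}
The \emph{count of probes twisted by $\bC$} is
$$\zeta_{\bC}:=\sum_{T\ \mathrm{probe}}\epsilon(T)\,z_{h_\bC(T)},$$
where there is an independent formal variable $z_G$ for each subgroup $G$ of $H_1(X\setminus\bC)$. The configuration $\bC$ is \emph{visible} if the subgroups $G$ for which $z_G$ has non-zero coefficient in $\zeta_\bC$ generate $H_1(X\setminus\bC)$.
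\end{Def}

\begin{Def}
The \emph{twisted count} associated with $(\bA,\B)$ is
$$N(\bA,\B,J):=\sum_{\bC\ \mathrm{visible}}\ \prod_{i=1}^l\epsilon(C_i).$$
\end{Def}

Visibility prevents the components of a configuration from colliding or becoming multiple covers, because of the following lemma.

\begin{Lemma}\label{LemInvisible}
Let $U\subset X$ be an open set disjoint from all the probes, and let $m\geq2$. Suppose that a non-trivial combination $\sum x_iC_i$, $x_i\in\Z/m$, of components of $\bC$ contained in $U$ is zero in $H_2(U,\Z/m)$. Then $\bC$ is not visible.
\end{Lemma}

\begin{proof}
Choose a $3$-chain in $U$, with coefficients in $\Z/m$, whose boundary is $\sum x_iC_i$. Intersection with it defines a homomorphism $H_1(X\setminus\bC)\to\Z/m$. This takes the value $\pm x_i$ on a meridian of $C_i$, so it is not zero. It vanishes on the loops outside $U$, and hence on every $h_\bC(T)$.
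\end{proof}

\subsection{Proof of the symplectic invariance}

\begin{Prop}\label{PropInv}
$N(\bA,\B,J)$ does not depend on the generic $J$ and is constant along paths of symplectic forms.
\end{Prop}

\begin{proof}
Take a path $J_t$ as in Theorem \ref{ThmTaubes}. Away from the exceptional values, configurations and probes move together by an ambient isotopy, so the count is constant. Near an exceptional value, let $U$ be a thin tubular neighborhood of $C^*$. It contains the tori that appear or disappear, and it misses all the other tori under consideration, except $C^*$ itself in case (b).

Suppose that we are in case (a) and that $C^\pm$ are probes. Then no configuration meets $U$. The tori $C^\pm$ are isotopic in $U$ and have opposite signs, so they cancel in every $\zeta_\bC$.

Suppose that we are in case (a) and that $C^\pm$ are not probes. Then $U$ misses the probes. A configuration containing both tori is not visible, by Lemma \ref{LemInvisible} applied to $C^+-C^-$. The configurations containing exactly one of them come in pairs, which differ by an isotopy supported in $U$. The two members of a pair have opposite signs, and one is visible if and only if the other is. So their contributions cancel.

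In case (b), the class $[C']=2[C^*]$ is not primitive. Hence $C'$ is not a probe and $[C']$ is one of the $A_i$. By our assumption on $\B$, the torus $C^*$ is not a probe either, so $U$ misses the probes. Since $C'$ is zero in $H_2(U,\Z/2)$, no configuration containing it is visible.

In all cases the remaining configurations and probes move by an ambient isotopy through the exceptional value.
\end{proof}

\section{Fibered links and deformation cones}\label{S4}

\subsection{Pseudo-Anosov flows}
Let $Y$ and $\Cone$ be as in the introduction, so that $b_1(Y)\geq2$. Fix a primitive integral class $u\in\Cone$, and write $\deg h:=u(h)$ for $h\in H_1(Y)$.

The monodromy of $u$ is a pseudo-Anosov homeomorphism $\phi$ of a closed surface $\overline\Sigma$, with a finite invariant set of punctures and stretch factor $\lambda$. Blowing up the punctures, we regard its suspension as a flow on $Y$. The closed orbits on the boundary torus $\partial_jY$ all represent one primitive class $d_j\in H_1(\partial_jY)$. The set $\Orb$ consists of the \emph{boundary orbits} $d_j$ and of the closed orbits in the interior. An interior orbit is \emph{singular} if it passes through a singular point of the invariant foliations, and \emph{regular} otherwise.

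\begin{Thm}[Fried, \cite{Fr1}, \cite{Fr2}; see also \cite{LMT}]\label{ThmFried}
A class $v\in H^1(Y,\R)$ lies in $\Cone$ if and only if $v(\gamma)>0$ for every $\gamma\in\Orb$. In that case, for every closed $1$-form $\alpha$ representing $v$ there are $c,c'>0$ such that $\int\alpha\geq c\ell-c'$ along every flow segment of duration $\ell$.
\end{Thm}

We need two facts about the homology classes of the orbits. In both of them $L^\circ$ is a finite set of interior orbits containing the singular ones.

\begin{Lemma}\label{LemChar}
There is a homomorphism $\chi:H_1(Y\setminus L^\circ)\to\{\pm1\}$ such that $\chi(d_j)=1$ for all $j$, and every regular orbit $g\notin L^\circ$ has Lefschetz sign $-\chi(g)$.
\end{Lemma}

\begin{proof}
The unstable directions in the pages form a line field on $Y\setminus L^\circ$. Let $\chi$ be its orientation character. The return map of a regular orbit has eigenvalues $\chi(g)\lambda^{\pm\deg g}$, which gives the sign. The return map of a boundary orbit fixes the prongs of its puncture, so it preserves the orientation of the line field.
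\end{proof}

\begin{Lemma}\label{LemRich}
For every sufficiently large prime $n$ there is a non-empty finite set of regular orbits of degree $n$ such that:
\begin{enumerate}
\item each of them is primitive in $H_1(Y)$;
\item they generate a subgroup of $H_1(Y\setminus L^\circ)$ containing all the classes of degree zero.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\delta\notin L^\circ$ be a regular orbit of degree $q$, and let $W\subset\overline\Sigma$ be the union of the stable and unstable leaves through its points. These leaves are dense, and they miss $L^\circ$ and the punctures. A point $x$ homoclinic to $\delta$ gives a loop $\Gamma_x$: go from $\delta$ to $x$ along an unstable leaf, return along a stable leaf, and close up along $\delta$. We use three facts.

(i) Every class of degree zero in $H_1(Y\setminus L^\circ)$ is an integer combination of $\delta$ and the $\Gamma_x$. Indeed it is represented by loops in a page, and each loop is homotopic to a staircase with sides in $W$.

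(ii) There is an $x_0$ with $\deg\Gamma_{x_0}\equiv1 \pmod q$, because every unstable leaf in $W$ meets every stable one.

(iii) Given homoclinic points $x_1,\dots,x_m$, with $m\geq1$, the class $\sum\Gamma_{x_i}+j\delta$ of $H_1(Y\setminus L^\circ)$ contains a regular orbit for all large $j$. To see this, follow long segments of the orbits of the $x_i$ in turn, jumping from one to the next near $\delta$, and apply the closing lemma. The segments stay at a fixed distance from $L^\circ$ and the punctures, so the resulting periodic orbit has the stated class. It is simple if one of the stays near $\delta$ is much longer than the others.

We first arrange that $[\delta]/q\in H_1(Y,\R)$ is not an integral class. By (i) and $b_1(Y)\geq 2$, some $\Gamma_x$ is not proportional to $\delta$ in $H_1(Y)$. For the orbits $g$ in the classes $\Gamma_x+j\delta$, the vectors $[g]/\deg g$ converge to $[\delta]/q$ and are different from it. So they are not integral for large $j$, and we replace $\delta$ by such a $g$.

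Now fix a finite set of generators of the group of classes of degree zero. By (i), each generator can be written as
$$e=\sum\Gamma_{x_i}-\sum\Gamma_{x_i'}+j\delta.$$
Add to both lists the same number of copies of $x_0$, between $1$ and $q$, chosen so that their total degrees are congruent to $n$ modulo $q$. For large $n$, (iii) gives two regular orbits of degree $n$ whose difference is $e$ plus a multiple of $\delta$. This multiple has degree zero, so it vanishes. This proves (2).

Only finitely many lists are used as $n$ varies. Hence the orbits just constructed satisfy $[g]/n=[\delta]/q+O(1/n)$ in $H_1(Y,\R)$. For large $n$ their classes are therefore not divisible by $n$. Since their degree is the prime $n$, they are primitive.
\end{proof}

\subsection{The manifolds $X_Y$}\label{S4.2}
We begin by smoothing the flow. Around a singular point or a puncture with $k$ prongs, take flat polar coordinates $(r,\theta)$, with $\theta\in\R/k\pi\Z$ and area form $\Omega=r\,dr\wedge d\theta$. In these coordinates $\phi$ is the time-$\log\lambda$ map of the Hamiltonian $\frac12r^2\sin2\theta$, followed by an isometry $R$ that shifts $\theta$ by a multiple of $\pi$. So near the corresponding orbit the suspension flow can be written on the mapping torus of $R$, as $\partial_t$ plus $\log\lambda$ times the Hamiltonian vector field. We call these the \emph{model neighborhoods}.

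Choose a small $\rho>0$, and a smooth function $f$ that vanishes on $[0,\rho]$, has $f'>0$ on $(\rho,\infty)$ and equals $r^2/2$ on $[2\rho,\infty)$. Replace the Hamiltonian by $f(r)\sin2\theta$, and remove the discs $r<\rho/2$ around the punctures. We obtain a smooth flow on $Y$, whose return map $\psi$ preserves $\Omega$. The regions $r\leq\rho$ are called the \emph{cores}; there $\psi=R$. In the model neighborhoods the new Hamiltonian flow satisfies
\begin{equation}\label{EqModel}
\dot r=\frac{2f}{r}\cos2\theta,\qquad \dot\theta=-\frac{f'}{r}\sin2\theta,\qquad \frac{d}{dt}\big(f\cos2\theta\big)=\frac{2ff'}{r}.
\end{equation}
The first equation gives $|\dot r|\leq4r$. Therefore, given $\ell$, for small $\rho$ we have:
\begin{itemize}
\item[$(*)$] a flow segment of duration at most $\ell$ is either a segment of the pseudo-Anosov flow avoiding $\{r\leq 2\rho\}$, or is contained in a model neighborhood.
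\end{itemize}

Near $\partial_jY$ the new flow is periodic with orbits of class $d_j$, so the tori $S^1\times(\mbox{orbit})$ fiber a collar of $S^1\times\partial_jY$. Let $E$ be the complement of a fibered neighborhood of a regular fiber in a rational elliptic surface $E(1)$ whose singular fibers are nodal. We define $X=X_Y$ by attaching a copy $E_j$ of $E$ to each $S^1\times\partial_jY$, matching the torus fibrations.

Every orientation preserving diffeomorphism of $\partial E$ extends over $E$ (\cite[Section 8.3]{GS}), so $X$ is the link surgery manifold of \cite{FS} and \cite{MT}. It is simply connected, because $E$ is and the meridians normally generate $\pi_1(Y)$. Since $H^3(E,\partial E)=0$, every class in $H^2(S^1\times Y)$ extends to $X$. Consequently $\gamma\mapsto[T_\gamma]$ embeds $H_1(Y)$ as a direct summand $V$ of $H_2(X)$, and $p$ is surjective. The intersection form vanishes on $V$. We transport $\deg$ to $V$.

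We call \emph{leaves} the surfaces $S^1\times(\mbox{flow line})$ and the fibers of the $E_j$. Extend $\Omega$ to a closed $2$-form $\tau$ on $X$ by pulling back area forms from the bases of the $E_j$. Away from the nodes, the kernel of $\tau$ is the tangent plane of the leaves. The class $[\tau]$ vanishes on $V$.

A closed $2$-form $\eta$ is \emph{positive} if it is positive on the leaves and K\"ahler near the singular fibers. Then $\eta\wedge\tau>0$ away from the nodes, so $\eta+M\tau$ is symplectic for all large $M$. The positive forms are a convex set, so all these symplectic forms lie in one deformation class.

\begin{Lemma}\label{LemPositive}
Let $a\in H^2(X,\R)$, and suppose that $p(a)$ is represented by a closed $1$-form $\alpha$ which is positive on the flow of $\psi$. Then $a$ contains a positive form. On $S^1\times Y$ it can be taken equal to $ds\wedge\alpha+\beta$, for any closed $2$-form $\beta$ on $Y$ representing $a|_Y$.
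\end{Lemma}

\begin{proof}
This is the patching argument of Thurston and Gompf (\cite[Theorem 10.2.18]{GS}). The form $ds\wedge\alpha+\beta$ is positive on the leaves. Extend it to a closed form $\xi$ in the class $a$. The class $a$ is positive on the fibers of $E_j$, which are irreducible. So the base of $E_j$ has an open cover such that, over each open set, some $\xi+d\vartheta_i$ is positive on the fibers. We can take these forms to be K\"ahler near the singular fibers, and $\vartheta_i=0$ near the boundary. For a partition of unity $\{\varrho_i\}$ on the base, locally constant near the critical values, $\xi+d(\sum\varrho_i\vartheta_i)$ is positive.
\end{proof}

Taking $\alpha=dt$ and $\beta=0$, and adding $M\tau$, we obtain the symplectic form $\omega_Y$. On $S^1\times Y$ it equals $ds\wedge dt+M\Omega$. The parameters $\rho$ and $f$ vary in a connected set. Hence the deformation class of $\omega_Y$ does not depend on them, under identifications of the manifolds that respect the classes $[T_\gamma]$. For the same reason it is unchanged by small area preserving perturbations of $\psi$ in the interior.

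\begin{Prop}\label{PropLower}
$\Cone\subset p\big(\D(X,\omega_Y)\big)$.
\end{Prop}

\begin{proof}
Represent $v\in\Cone$ by a closed form $\alpha$ that equals $a_1\,dt+a_2\,d\theta$ in each model neighborhood. Here the constants depend on the neighborhood, and $a_2=0$ at the singular orbits. We have $a_1>0$, because $v$ is positive on the singular and boundary orbits. With $c,c'$ as in Theorem \ref{ThmFried}, choose $\ell$ such that $c\ell>c'$ and $a_1\ell>|a_2|\pi/2$ in every model neighborhood. Then choose $\rho$ so that $(*)$ holds.

By (\ref{EqModel}), a flow line in a model neighborhood never crosses the rays $\sin2\theta=0$, so $\theta$ varies by at most $\pi/2$ along it. It follows that $\int\alpha>0$ along every segment of duration $\ell$ of the smooth flow. The average of the pull-backs of $\alpha$ by the flow over the times $[0,\ell]$ is then a closed form in the class $v$ which is positive on the flow.

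By Lemma \ref{LemPositive}, any $a$ with $p(a)=v$ satisfies $a+M[\tau]\in\D(X,\omega_Y)$ for large $M$. Finally $p([\tau])=0$.
\end{proof}

\subsection{The holomorphic tori of $X_Y$}

\begin{Notation}
We attach a weight $w(\gamma)$ to each $\gamma\in\Orb$.
\begin{itemize}
\item If $\gamma$ is regular, $w(\gamma)$ is its Lefschetz sign.
\item If $\gamma$ is singular with $k\geq3$ prongs, $w(\gamma)$ is the fixed point index of its return map. This is $1-k$ if the prongs are fixed, and $1$ otherwise.
\item If $\gamma=d_j$, the corresponding punctures have $k$ prongs and the first return of $R$ rotates them with order $o$, then $w(\gamma):=-k/o$.
\end{itemize}
What matters is that $w(\gamma)$ is never zero. For $\gamma=d_j$ we take $T_\gamma$ to be a regular fiber of $E_j$.
\end{Notation}

\begin{Prop}\label{PropModel}
Let $n$ be at least the degree of every singular or boundary orbit. Let $\mathcal A\subset V$ be a finite set of classes of positive degree at most $n$. There are a form in the deformation class of $\omega_Y$, a generic $J$, and disjoint open sets $U_\gamma\supset T_\gamma$, for $\gamma\in\Orb$ with $\deg\gamma\leq n$, such that:
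\begin{enumerate}
\item every $J$-torus with class in $\mathcal A$ lies in some $U_\gamma$ and is homologous in $U_\gamma$ to $mT_\gamma$ for some $m\geq1$, called its \emph{multiplicity};
\item if $[T_\gamma]\in\mathcal A$, the signs of the tori of multiplicity one in $U_\gamma$ add up to $w(\gamma)$. If $\gamma$ is regular there is exactly one such torus, and it is isotopic to $T_\gamma$ in $U_\gamma$.
\end{enumerate}
\end{Prop}

\begin{proof}
Take $\rho$ so small that $(*)$ holds with $\ell=n$ and that the regular orbits of degree at most $n$ are unaffected by the smoothing. The function $f\cos2\theta$ is invariant under $R$, and by (\ref{EqModel}) it increases strictly outside the cores. So every other closed orbit of $\psi$ of degree at most $n$ lies in a core.

If $\gamma$ is regular, let $U_\gamma$ be a thin neighborhood of $T_\gamma$. If $\gamma$ is singular, let $U_\gamma$ be the product of $S^1$ with a small neighborhood of its core. For $\gamma=d_j$ do the same and add $E_j$.

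We perturb $\psi$ inside these sets in two steps. First, in each boundary core we compose $\psi$ with a small twist along the circles $r=\mathrm{const}$, so that on some annulus the return map is an irrational rotation. We call this annulus the \emph{barrier}. Second, we make non-degenerate all closed orbits of degree at most $n$, except those between the barriers and $\partial Y$ (\cite{Ro}). If the perturbation is small, every closed orbit of degree at most $n$ stays close to an iterate of an unperturbed one. So every compact leaf of degree at most $n$ lies in some $U_\gamma$, and is homologous there to a positive multiple of $T_\gamma$.

Let $J_0$ be a compatible structure that is standard on $S^1\times Y$, makes the leaves holomorphic and is the given complex structure near the singular fibers. The form $\tau$ is non-negative on $J_0$-complex lines, and vanishes only on those tangent to the leaves. Since $[\tau]$ vanishes on $V$, every connected $J_0$-holomorphic curve with class in $V$, possibly singular or multiply covered, is supported on a single compact leaf. By Gromov compactness, (1) holds for every generic $J$ close enough to $J_0$.

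Let $\gamma$ be an interior orbit. By Proposition \ref{PropSign}, the tori of multiplicity one in $U_\gamma$ correspond to the closed orbits of $\psi$ of degree $\deg\gamma$ near $\gamma$, with their Lefschetz signs. If $\gamma$ is regular there is just one. If $\gamma$ is singular, the signs add up to the index of $\psi^{\deg\gamma}$ on a disc around a point of $\gamma$. This index is $w(\gamma)$, since $\psi^{\deg\gamma}=\phi^{\deg\gamma}$ near the boundary of a suitable disc containing no other fixed points.

Now let $\gamma=d_j$. No compact leaf meets the barrier, so the tori in $U_\gamma$ fall into two groups.

The tori on the side of the interior of $Y$ are again counted by Lefschetz signs. Fill in the barrier around one puncture with an irrationally rotating disc. The total index of $\psi^{\deg d_j}$ near the puncture is then $1-k$, and the center of the disc contributes $1$. Each closed orbit of class $d_j$ accounts for $o$ of the remaining fixed points. So this group contributes $-k/o$.

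It remains to show that the tori on the other side contribute zero. This side is a copy $E'$ of $E$. Complete it to $E(1)$ by adding $T^2\times D^2$, foliated by the product of $S^1$ with the suspension of a small irrational rotation, and extend $\tau$ accordingly. The new piece has one compact leaf, of sign $+1$. The leaves are close to the fibers, so a K\"ahler form of $E(1)$ is positive on them.

On $E'$, interpolate linearly between this K\"ahler form and our positive form, add a large multiple of $\tau$, and keep the leaves holomorphic. Throughout the interpolation, and after a small generic perturbation of it, the tori in the fiber class stay away from the barrier. The fiber class is primitive in $E'$, so the usual cobordism shows that their signed count in $E'$ is constant. We may therefore compute this count inside $E(1)$. There the total count in the fiber class is $1$, given by the cubic through nine general points (see also \cite[Section 1]{IP}). The piece $T^2\times D^2$ contributes $1$, so $E'$ contributes $0$.
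\end{proof}

\subsection{Computation of the twisted count}
Fix $D$ at least as large as the degree of every singular or boundary orbit. Set
$$L:=\{\gamma\in\Orb\ |\ \deg\gamma\leq D\},$$
and let $L^\circ\subset L$ be the set of interior orbits. Let $\bA:=([T_\gamma])_{\gamma\in L}$.

Choose a prime $n>D$ to which Lemma \ref{LemRich} applies, and let $\B$ be the set of classes $[T_g]$ of the orbits that it provides. These classes are primitive in $H_2(X)$, because $V$ is a direct summand. No entry of $\bA$ is a multiple of one of them, because of the degrees. All the classes involved are represented by symplectic tori of square zero, so they are annihilated by $c_1$. Hence $(\bA,\B)$ satisfies the assumptions of Section \ref{S3}.

\begin{Prop}\label{PropCount}
Let $s_L\geq1$ be the number of permutations of $L$ that preserve the homology classes. Then, on $(X,\omega_Y)$,
$$N(\bA,\B,J)=s_L\prod_{\gamma\in L}w(\gamma)\neq0.$$
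\end{Prop}

\begin{proof}
By Proposition \ref{PropInv} we may use the structure $J$ of Proposition \ref{PropModel}. A probe has a primitive class of degree $n>D$. So it has multiplicity one and lies in $U_g$ for a regular orbit $g$ of degree $n$. Thus the probes are small perturbations of the tori $T_g$, for the regular orbits $g$ with $[T_g]\in\B$. They miss the sets $U_\gamma$ with $\gamma\in L$, and every component of a configuration lies in one of these sets.

Let $\bC$ be visible. A component of multiplicity $m>1$ in $U_\gamma$ would be zero in $H_2(U_\gamma,\Z/m)$. Two components $C_1,C_2$ of multiplicity one in the same $U_\gamma$ would satisfy $C_1-C_2=0$ in $H_2(U_\gamma)$. Lemma \ref{LemInvisible} excludes both possibilities. Since $\bC$ has $|L|$ components, it contains exactly one torus of multiplicity one in each $U_\gamma$, $\gamma\in L$.

We claim that every configuration of this kind is visible. Since $X$ is simply connected,
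$$H_1(X\setminus\bC)\cong\Z^L/H_2(X),$$
and the class of a loop is given by the intersection numbers of a spanning surface with the components. For a loop outside the sets $U_\gamma$, $\gamma\in L$, these numbers depend only on the class of each component in $H_2(U_\gamma)$. So in computing $\zeta_\bC$ we may replace $\bC$ by $T_L:=\bigcup_{\gamma\in L}T_\gamma$.

The complement of a regular fiber in $E_j$ has first homology $\Z$. The map from $H_1(\partial E_j)$ to it is onto, and its kernel is the first homology of the fiber, which is generated by $[S^1]$ and $d_j$. By Mayer-Vietoris,
$$H_1(X\setminus T_L)\cong H_1(Y\setminus L^\circ)/\langle d_j\ \mbox{for all } j\rangle,$$
and the holonomy group of $T_g$ is generated by the class of $g$.

By Lemma \ref{LemChar}, the character $\chi$ descends to this quotient. The sign of $T_g$ is $-1$ if $\chi$ is trivial on its holonomy group, and $+1$ otherwise. So probes with the same holonomy group have the same sign, and \emph{there is no cancellation in $\zeta_\bC$}. By Lemma \ref{LemRich}, the classes of the probes generate a subgroup of $H_1(Y\setminus L^\circ)$ containing all the classes of degree zero and a class of degree $n$. The degree of $d_1$ is coprime to $n$, so they generate the whole quotient. This proves the claim.

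A visible configuration is therefore the choice of a permutation of $L$ preserving the homology classes, and of one torus of multiplicity one in each $U_\gamma$. By Proposition \ref{PropModel}(2), each permutation contributes $\prod w(\gamma)$.
\end{proof}

\begin{Rmk}
It is essential that $L$ contains \emph{all} the orbits of degree at most $D$. This forces every visible configuration to use the same set of orbits, so that different configurations cannot cancel. It also puts the singular and boundary orbits in the configuration, which is what makes $\chi$ a function of the holonomy.
\end{Rmk}

\begin{proof}[Proof of Theorem \ref{ThmTori}]
Enlarge the given finite set to the set $L$ above, for a large $D$. By Propositions \ref{PropInv} and \ref{PropCount}, $N(\bA,\B,J)\neq0$ for every generic $\omega$-compatible $J$. In particular a configuration exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCone}]
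If $\omega$ can be joined to $\omega_Y$, Theorem \ref{ThmTori} gives
$$p([\omega])(\gamma)=\int_{C_\gamma}\omega>0\qquad\mbox{for every }\gamma\in\Orb.$$
So $p([\omega])\in\Cone$ by Theorem \ref{ThmFried}. The opposite inclusion is Proposition \ref{PropLower}.
\end{proof}

\subsection{A homotopy $K3$ surface}
We now use Dunfield's observation \cite{Du} that the kernel of the Burau representation produces fibered cones which the Alexander polynomial does not see. Let $B_b(x)$ be the reduced Burau matrix of a braid $b$ on five strands, and let $b_0:=\sigma_1\sigma_2\sigma_3\sigma_4$.

\begin{Lemma}\label{LemBraid}
There is a pseudo-Anosov braid $b$ on five strands with $B_b=B_{b_0}$.
\end{Lemma}

\begin{proof}
The kernel of the Burau representation on five strands is non-trivial (\cite{Bi}). It is a torsion-free normal subgroup consisting of pure braids, and it meets the center trivially. Hence it contains a pseudo-Anosov element $\kappa$ (\cite{Lo}, \cite{Iv}). Let $\mu^+$ and $\mu^-$ be its attracting and repelling projective foliations.

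Suppose that $b_0\mu^+=\mu^-$. Then $b_0\kappa b_0^{-1}$ and $\kappa$ share one fixed foliation, hence both, and $b_0$ exchanges $\mu^+$ and $\mu^-$. This is impossible, because $b_0$ has order five modulo the center. So $b_0\mu^+$ has a closed disc neighborhood missing $\mu^-$. For large $m$, the braid $b:=b_0\kappa^m$ maps this disc into its interior, so $b$ is not periodic.

The permutation of $b$ is a $5$-cycle. A reducing system would split the five punctures into blocks of equal size, between $2$ and $4$. So $b$ is irreducible, and therefore pseudo-Anosov.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmK3}]
Let $Y$ be the exterior of the two-component link formed by the closure of $b$ and its axis. It is hyperbolic, since $b$ is pseudo-Anosov. Let $u$ be the class of its fibration by punctured discs, let $\Cone$ be the fibered cone containing $u$, and set $(X,\omega):=(X_Y,\omega_Y)$.

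Let $t$ and $x$ be the meridians of the axis and of the closed braid. By \cite{Mo}, the Alexander polynomial of the link is $\det(1-tB_b(x))$. The eigenvalues of $B_b(x)=B_{b_0}(x)$ are the products of $x$ with the four non-trivial fifth roots of unity. Hence
$$\Delta_Y=1+z+z^2+z^3+z^4,\qquad z:=tx.$$
The class $z\in H_1(Y)$ has degree one. Let $Z:=[T_z]$, a primitive class with $\omega(Z)=1$.

By the link surgery formula (\cite{FS}, \cite{MT}), the basic classes of $X$ are the Poincar\'e duals of $0$, $\pm2Z$ and $\pm4Z$, and all have the same invariant $\pm1$. These are the invariants of the elliptic surface in (1). By \cite{Ta2}, the canonical class is dual to $4Z$, and $\GT(X,A)\neq0$ exactly for $A=0,Z,2Z,3Z,4Z$. The manifold $X$ is simply connected and spin, with Euler characteristic $24$ and signature $-16$. By Freedman's theorem it is homeomorphic to the $K3$ surface. This proves (1) and the description of the Taubes cone in (2).

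If $a(Z)>0$, adding $M\,\PD(Z)$ to $a$ increases $a^2$ by $2Ma(Z)$, and changes neither $a(Z)$ nor $p(a)$. So the Taubes cone is connected: two of its points can be pushed in the direction of $\PD(Z)$ until the segment between them lies in the cone. For the same reason $p(\T(X,\omega))$ is the whole half-plane
$$\{v\in H^1(Y,\R)\ |\ v(z)>0\}.$$

On the other hand the Thurston norm of a hyperbolic manifold is a norm (\cite{Th}). So $\Cone$ is the cone over a bounded segment, and its closure $\overline\Cone$ does not contain a half-plane. Hence
$$\T(X,\omega)\setminus p^{-1}(\overline\Cone)$$
is open and non-empty. By Theorem \ref{ThmCone} it is disjoint from $\D(X,\omega)$.
\end{proof}

In the two corollaries, $(X,\omega)$ and $Z$ are those just constructed.

\begin{Cor}\label{CorSurf}
There is a class $A\in H_2(X)$ with $A^2>0$, $A\cdot Z>0$ and $\omega(A)>0$, such that no positive multiple of $A$ is represented by a connected embedded symplectic surface, for $\omega$ or for any form joined to it.
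\end{Cor}

\begin{proof}
Take $A$ dual to an integral class of $\T(X,\omega)\setminus p^{-1}(\overline\Cone)$, and add a multiple of $Z$ to make its area positive. By Theorem \ref{ThmFried}, $A\cdot T_\gamma<0$ for some $\gamma\in\Orb$.

Suppose that $S$ is a surface as in the statement, and choose a compatible $J$ for which it is holomorphic. By Theorem \ref{ThmTori} and Gromov compactness, $[T_\gamma]$ is represented by a possibly reducible $J$-holomorphic curve. Since $S$ is connected and $S^2>0$, it meets every component of this curve non-negatively. This contradicts $A\cdot T_\gamma<0$.
\end{proof}

\begin{Cor}\label{CorAlt}
At least one of the following statements holds.
\begin{enumerate}
\item An open set of classes in the Taubes cone of $X$ contains no symplectic form at all.
\item The space of symplectic forms on the simply connected manifold $X$ with the same canonical class as $\omega$ is disconnected.
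\end{enumerate}
\end{Cor}

\begin{proof}
Suppose that $\omega'$ is symplectic and $[\omega']\in\T(X,\omega)\setminus p^{-1}(\overline\Cone)$. Its canonical class is the basic class of largest $\omega'$-area (\cite{Ta2}), which is dual to $4Z$. By Theorem \ref{ThmCone}, $\omega'$ cannot be joined to $\omega$.
\end{proof}

Two questions remain open.
\begin{enumerate}
\item Which alternative of Corollary \ref{CorAlt} holds? More generally, does $p$ send the class of every symplectic form on $X_Y$ into a fibered cone of $Y$?
\item Our obstructions come from tori. Can the deformation cone be smaller than the Taubes cone when the only basic classes are $\pm c_1(TX)$ and $c_1(TX)^2>0$?
\end{enumerate}

\end{document}
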